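\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[The cubic fractional NLS with weak dispersion]{On the global well-posedness of the cubic fractional Schr\"odinger equation with weak dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

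\begin{abstract}
We study the initial value problem for the cubic fractional Schr\"odinger equation on the line, with dispersion of order $0<\alpha<1$.

We prove that the defocusing equation is globally well-posed in $H^s(\R)$, $s>\frac12$, in the whole energy-subcritical range $\alpha>\frac12$. This was known for $\alpha>\frac23$. For every $0<\alpha<1$ and both signs of the nonlinearity, we also show that any Sobolev norm above scaling controls the solution, and that data of size $\eps$, with no spatial localisation, have lifespan longer than every power of $\eps^{-1}$. The proof factors the quartic interactions into bilinear ones, and uses frequency weights that are affine wherever the spectrum of the solution concentrates.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the initial value problem (IVP)
\begin{equation}\label{eq}
\begin{cases}
i\partial_tu=|D|^\alpha u+\kappa|u|^2u,\\
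u(0,x)=u_0(x),
\end{cases}\qquad x,t\in\R,
\end{equation}
where $u$ is complex valued, $0<\alpha<1$, $\kappa=\pm1$, and $|D|^\alpha$ is the Fourier multiplier with symbol $\omega(\xi)=|\xi|^\alpha$. This is the Majda--McLaughlin--Tabak (MMT) model \cite{MMT} with no derivatives in the nonlinearity. The value $\alpha=\frac12$ gives the dispersion relation of gravity waves on deep water. The flow conserves the mass $\|u\|_{L^2}^2$, the momentum $\int\xi|\widehat u|^2d\xi$, and the energy
\[
E(u)=\frac12\int\big||D|^{\alpha/2}u\big|^2dx+\frac\kappa4\int|u|^4dx .
\]
We call the equation defocusing when $\kappa=1$, since the energy is then positive.

The name refers to the energy only. For $\alpha<1$ we have $\omega''<0$ away from the origin, so when $\kappa=1$ a narrow wave packet is governed by the \emph{focusing} cubic NLS. The equation therefore carries long-lived soliton-like packets at high frequencies, known as quasisolitons \cite{ZDP}. They are the main obstacle to the dispersive estimates needed below.

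\subsection{Main results}

If $u$ is a solution, then so is
\begin{equation}\label{scaling}
K^{-\alpha/2}u(K^{-\alpha}t,K^{-1}x),\qquad K>0 .
\end{equation}
The critical Sobolev index is thus
\[
s_c=\frac{1-\alpha}2,
\]
and the energy is subcritical exactly when $\alpha>\frac12$. One expects smooth defocusing solutions to be global in this range; see \cite{KSM} for a numerical study.

The local theory stops well above scaling. Strichartz estimates give local well-posedness in $H^s(\R)$ for $s>\frac{2-\alpha}4$ \cite{Dinh,HS}. This reaches the energy space, and so gives global solutions, when $\alpha>\frac23$ \cite{Dinh}. The same restriction appears in Thirouin's result on the circle \cite{Th}. We know of no large data global regularity result for $\frac12<\alpha<\frac23$.

For small \emph{localised} data and $\alpha=\frac12$, Ionescu and Pusateri \cite{IP} proved global existence and modified scattering. Small data without localisation have been studied by Ifrim and Tataru for broad classes of cubic equations on the line. They obtain global solutions when wave packets are defocusing \cite{IT1,IT3,IT4}; see also \cite{IMT}. When wave packets are focusing, they obtain the lifespan $\eps^{-8}$ for data of size $\eps$ \cite{IT2,IT3}.

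\subsection{Global well-posedness}

Our first result covers the whole energy-subcritical range.

\begin{theorem}\label{Th-global}
Let $\frac12<\alpha<1$, $\kappa=1$ and $s>\frac12$. Then the IVP \eqref{eq} is globally well-posed in $H^s(\R)$, and
\[
\|u(t)\|_{H^s}\le Ce^{C|t|}\|u_0\|_{H^s},\qquad C=C(\alpha,s,\|u_0\|_{H^{\alpha/2}}).
\]
The same holds for $\kappa=-1$ if $\|u_0\|_{H^{\alpha/2}}$ is small enough.
\end{theorem}

\subsection{A priori bounds and lifespan}

Theorem \ref{Th-global} follows from an estimate that holds down to the scaling index, for both signs.

\begin{theorem}\label{Th-apriori}
Let $0<\alpha<1$, $\kappa=\pm1$, $s>\frac12$, $s_c<\sigma\le s$ and $M\ge1$. There are constants $C,R_0>0$ and a function $T:(0,\infty)\to(0,\infty)$, with
\[
T(R)=R^{-M}\qquad\text{for }R\le R_0,
\]
such that the following holds. If $u_0\in H^s(\R)$ and $\|u_0\|_{H^\sigma}\le R$, then the solution of \eqref{eq} exists for $|t|\le T(R)$, and on this interval
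\[
\|u(t)\|_{H^{s'}}\le C\|u_0\|_{H^{s'}},\qquad \sigma\le s'\le s .
\]
\end{theorem}

In particular, if a solution blows up in finite time, then its $H^\sigma$ norm tends to infinity for every $\sigma>s_c$.

\begin{remark}
The index $s_c$ cannot be lowered, since norm inflation occurs for $0<\sigma<s_c$ \cite{CP}. The time $\eps^{-8}$ is conjectured to be optimal for generic equations in the class of \cite{IT2,IT3}. Theorem \ref{Th-apriori} does not conflict with this, because our proof uses the exact conservation of both mass and momentum.
\end{remark}

\begin{remark}
We do not prove uniqueness in the energy space for $\alpha\le\frac23$. In the energy-critical case $\alpha=\frac12$ we obtain Theorem \ref{Th-apriori}, but not global existence.
\end{remark}

\subsection{Strategy of the proof}

Panthee, Patterson and Wang \cite{PPW}, building on \cite{CHKL,Tao1}, solve the MMT model locally for $1<\alpha\le2$ by factoring the quartic multiplier into two bilinear ones. Each factor is estimated in $L^2_{t,x}$, with a gain coming from the difference of the group velocities. We use this factorisation at every scale $W$ of the distance between the interacting frequencies. Since we work below the threshold $\frac{2-\alpha}4$ of the contraction argument, the bilinear estimates have to be proved for the nonlinear solution itself. For this we use interaction functionals \cite{CGT,PV}, in the frequency-localised form of Ifrim and Tataru \cite{IT1,IT2}, together with Tao's frequency envelopes \cite{Tao2}. Earlier a priori bounds below such a threshold, for the cubic NLS, are in \cite{CCT,KT}.

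Bilinear estimates fail over long times inside a soliton. However, a soliton of mass $\mu$ occupies a frequency interval of length about $\mu$, where $|\widehat u|^2$ has size one. Our idea is to prove bilinear estimates only where the averages of $|\widehat u|^2$ are below a small level $\eta$, and to make the other frequencies irrelevant.

To do so, we replace a frequency weight by its chords on the intervals where $|\widehat u|^2$ concentrates. Interactions inside such an interval conserve mass and momentum, so they do not change the weighted mass. The intervals move with the solution. We choose them by a concave envelope, and then their motion produces no error term. The outcome is a bound for the interactions at level $\eta$ by a small multiple of those at higher levels, which can be iterated as often as needed.

The envelope construction is the one-dimensional case of partial balayage \cite{GS}, also known from the divisible sandpile \cite{LP}. Weights that ignore the internal motion of clusters go back to Graf's work on $N$-body scattering \cite{Graf}.

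\medskip
\noindent{\bf Organisation of the paper:}
Section \ref{sec-2} contains the notation and two elementary lemmas. There we also state the main estimate, Proposition \ref{prop-main}, and deduce both theorems from it. Section \ref{sec-3} constructs the modified mass densities. Section \ref{sec-4} proves the bilinear estimates near frequency one. Section \ref{sec-5} estimates the remaining trilinear interactions and proves Proposition \ref{prop-main}.

\section{Function spaces and preliminary estimates}\label{sec-2}

We use the unitary Fourier transform, and write $\langle z\rangle=(1+|z|^2)^{1/2}$, $\|f\|_p=\|f\|_{L^p(\R)}$ and $f^z=f(\cdot+z)$. Dyadic numbers are elements of $2^\Z$. If $a''$ is a measure, $\|a''\|$ is its total variation. Fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and put
\[
P_{\xi,w}=\chi\Big(\frac{D-\xi}w\Big),\qquad \Pi_K=\mathbf 1_{\{K/2\le|D|\le2K\}} .
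\]

Let $\cN=u\bar uu$, and let $\xi_1,\xi_2,\xi_3$ be the frequencies of the three copies of $u$. We denote by $\cN_{\le W}$, $\cN_W$ and $\cN_{>W}$ the result of inserting in $\cN$ the symbols
\[
\chi_{\le W}=\chi\Big(\frac{\xi_1-\xi_2}W\Big)\chi\Big(\frac{\xi_3-\xi_2}W\Big),\qquad
\chi_W=\chi_{\le W}-\chi_{\le W/2},\qquad 1-\chi_{\le W}.
\]
These symbols are Fourier transforms of measures of mass $O(1)$.

\subsection{Densities}

Let $l\in\{2,4\}$ and $r(\xi)=\int_{\R^l}e^{i(\xi_1z_1-\xi_2z_2+\cdots-\xi_lz_l)}\check r(z)\,dz$, with $\check r\in L^1$. The density with symbol $r$ and its primitive are
\[
\rho_r(f_1,\dots,f_l)=\int\check r(z)\,f_1^{z_1}\overline{f_2^{z_2}}\cdots\overline{f_l^{z_l}}\,dz,
\qquad \cM_r(y)=\int_{-\infty}^y\rho_r\,dx .
\]
Unless stated otherwise, all the arguments equal $u(t)$. For $l=2$ we have $\cM_r(\infty)=\int r(\xi,\xi)|\widehat u|^2d\xi$.

Put $k_W(z)=W\langle Wz\rangle^{-2}$. For a symbol in any number of variables, let $\|r\|_W$ and $|r|_*$ be the best constants in
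\[
|\check r(z)|\le\|r\|_W\prod_ik_W(z_i),\qquad
\int_{|z|\ge R}|\check r|\,dz\le\frac{|r|_*}{1+R}\quad(R\ge0).
\]
Then $|\rho_r|\le\|r\|_W\prod_ik_W*|f_i|$, and $|r|_*\les W^{-1}\|r\|_W$ if $W\le1$. A smooth bump function adapted to a cube of side $O(W)$ has $\|r\|_W\les1$. Since $k_W*k_W\les k_W$, we have $\|rr'\|_W\les\|r\|_W\|r'\|_W$, also when $r'$ is a function of only one of the variables. If a function $a$ of one variable is supported in an interval of length $O(W)$, then $|\check a(z)|\les\min(W^2,z^{-2})\|a''\|$, so that
\begin{equation}\label{onevar}
\|a\|_W\les W\|a''\| .
\end{equation}

Given a small parameter $h>0$, we set
\[
n=\log(1/h),\qquad \phi(z)=\langle z\rangle^{-1}\langle hz\rangle^{-1},\qquad [f]=\phi*|f|^2 .
\]
For $h\le W\le1$ we have $k_W\les\phi$. Also $\phi(z/2)\le4\phi(z)$. Hence
\begin{equation}\label{phi}
\|\phi\|_1\les n,\qquad \phi*\phi\les n\phi,\qquad (k_W*|f|)^2\les k_W*|f|^2\les[f].
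\end{equation}

The first lemma says that a density whose symbol vanishes on
\[
\Gamma=\{\xi_1-\xi_2+\xi_3-\xi_4=0\}
\]
has an almost local primitive.

\begin{lemma}\label{lem-flux}
If $r$ vanishes on $\Gamma$ and all four arguments equal $f\in L^2\cap L^\infty$, then
\[
|\cM_r(y)|\les|r|_*\|f\|_\infty^2\big(n[f](y)+h\|f\|_2^2\big).
\]
\end{lemma}

\begin{proof}
Integrate first in $x$ and then in $z$. If we replace the condition $x<y$ by $x+z_4<y$, the inner integral depends only on the differences $z_i-z_4$. The image of $\check r\,dz$ under $z\mapsto(z_i-z_4)_{i\le3}$ has Fourier transform $r|_\Gamma=0$, so the modified integral vanishes. Therefore
\[
|\cM_r(y)|\le\|f\|_\infty^2\int|\check r(z)|\int_{|x-y|\le2|z|}|f(x)|^2dx\,dz .
\]
For $|z|\le1/h$ the inner integral is $O(\langle z\rangle[f](y))$, and $\int_{|z|\le1/h}\langle z\rangle|\check r|\les n|r|_*$. For $|z|>1/h$ we bound it by $\|f\|_2^2$.
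\end{proof}

\subsection{Concave envelopes}

Let $0\le f\in L^1(\R)$ and $\lambda>0$. Choose $F\in C^1$ with $F''=f-\lambda$, let $\overline F$ be its least concave majorant, and put
\[
U_f=\overline F-F,\qquad B_f=\{U_f>0\}.
\]
For $a\in C_c^2(\R)$, let $a_f$ be the continuous function which equals $a$ outside $B_f$ and is affine on each component of $B_f$.

\begin{lemma}\label{lem-sweep}
The following statements hold.
\begin{itemize}
\item[(i)] $|B_f|\le\|f\|_1/\lambda$ and $0\le U_f\le\|f\|_1^2/\lambda$.
\item[(ii)] If $\zeta\notin B_f$, then $\int_{|\xi-\zeta|\le R}f\le4\lambda R$ for all $R>0$.
\item[(iii)] The measure $a_f''$ is supported outside $B_f$, and $\|a_f''-a''\|\le2|B_f|\,\|a''\|_\infty$.
\item[(iv)] Let $\tau\mapsto f_\tau$ be bounded in $L^1$ and continuously differentiable in $L^1_{\rm loc}$. Then $\int a''U_{f_\tau}$ is locally Lipschitz in $\tau$, and
\[
\frac d{d\tau}\int a''U_{f_\tau}\,d\zeta=\int(a_{f_\tau}-a)\,\partial_\tau f_\tau\,d\xi\qquad\text{for a.e. }\tau .
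\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $F=-\lambda\xi^2/2+O(\langle\xi\rangle)$, we have $\overline F\le C-\lambda\xi^2/4$. The function $\overline F$ is affine on each component of $B_f$, so the components are bounded. The graph of $F$ is tangent to this line at both endpoints. Hence $f-\lambda$ has mean zero on each component, which bounds $|B_f|$.

Let $G_S\ge0$ be the Dirichlet Green function of $-d^2/d\xi^2$ on an interval $S$, extended by zero. The chord of $F$ over $S$ exceeds $F(\zeta)$ by $\int G_S(\zeta,\xi)F''(\xi)d\xi$. Thus
\begin{equation}\label{maxformula}
U_f(\zeta)=\max_{S\ni\zeta}\int G_S(\zeta,\xi)(f(\xi)-\lambda)\,d\xi .
\end{equation}
A maximiser $S(\zeta)$ is the component of $B_f$ containing $\zeta$, or the point $\{\zeta\}$ if $\zeta\notin B_f$. Since $G_S\le|S|$, this proves (i).

For $\zeta\notin B_f$, the concavity of $\overline F$ gives $F(\zeta+2R)+F(\zeta-2R)\le2F(\zeta)$. This means that $\int(2R-|\xi-\zeta|)_+f\le4\lambda R^2$, and (ii) follows.

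Next,
\begin{equation}\label{chord}
a_f(\xi)-a(\xi)=\int_{B_f}a''(\zeta)G_{S(\zeta)}(\zeta,\xi)\,d\zeta .
\end{equation}
Here $\partial_\xi^2G_{S(\zeta)}(\zeta,\cdot)+\delta_\zeta$ is a probability measure on the endpoints of $S(\zeta)$. This proves (iii).

In (iv), the maximum in \eqref{maxformula} can be restricted to intervals of uniformly bounded length. So $U_{f_\tau}(\zeta)$ is locally Lipschitz in $\tau$, uniformly for $\zeta$ in the support of $a$. Where it is differentiable, its derivative equals that of any differentiable function touching it from below, and so it is $\int G_{S(\zeta)}(\zeta,\xi)\partial_\tau f_\tau\,d\xi$. We conclude by Fubini's theorem and \eqref{chord}.
\end{proof}

\subsection{The main estimate}

For $s>\frac12$ the space $H^s(\R)$ is an algebra, and \eqref{eq} is locally well-posed by contraction. The solution depends continuously on the data and conserves mass and energy. It persists as long as its $H^s$ norm is bounded, and it keeps any higher regularity of the data.

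An \emph{$L$-envelope} is a positive nonincreasing function $K\mapsto c_K$ on $(0,\infty)$ with $c_{K/2}\le Lc_K$. Given such a function and $T>0$, we put
\[
\ell_K=\min(K^{1-\alpha},TK)^{1/2},\qquad g_K=\ell_Kc_K .
\]

\begin{proposition}\label{prop-main}
Let $0<\alpha<1$, $L\ge1$, and let $M\ge1$ be an integer. There are $\eps,C_0>0$ with the following property. Suppose that $T>0$ and the $L$-envelope $c$ satisfy
\begin{equation}\label{envelope}
\sum_{K\ {\rm dyadic}}g_K\le\eps,\qquad \sup_{K>0}TK^\alpha g_K^M\le1 .
\end{equation}
Let $u\in C([0,T'];H^\infty)$, $T'\le T$, solve \eqref{eq}, with $\|\Pi_Ku_0\|_2\le c_K$ for all $K>0$. Then $\|\Pi_Ku(t)\|_2^2\le C_0c_K^2$ for all $K>0$ and $t\in[0,T']$.
\end{proposition}

The proof occupies Sections \ref{sec-3}--\ref{sec-5}. We first deduce the theorems.

\begin{proof}[Proof of Theorems \ref{Th-apriori} and \ref{Th-global}]
By approximation and time reversal, we may assume that $0\ne u_0\in H^\infty$ and $t\ge0$. The function
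\[
c_K=\big\|\min(1,2|\xi|/K)^{s+1}\,\widehat{u_0}\big\|_2
\]
is a $2^{s+1}$-envelope. For $\sigma\le s'\le s$ it satisfies
\[
\|\Pi_Ku_0\|_2\le c_K\le2^\sigma R\min(1,K^{-\sigma}),\qquad
\sum_{K\ {\rm dyadic}}K^{2s'}c_K^2\les\|u_0\|_{H^{s'}}^2 .
\]
Hence $g_K\le2^\sigma R\min(K^{s_c},K^{s_c-\sigma},(TK)^{1/2})$. Choose an integer $M'\ge\max(M+1,\frac\alpha{\sigma-s_c})$. Then $K^\alpha g_K^{M'}\le(2^\sigma R)^{M'}$ for all $K$.

It follows that \eqref{envelope}, with $M'$ in place of $M$, holds for $T=R^{-M}$ when $R$ is small. For any other $R$ it holds for some $T=T(R)>0$, by dominated convergence. Proposition \ref{prop-main} and the conservation of mass bound the $H^{s'}$ norms as long as the solution exists and $t\le T$. The solution therefore exists on $[0,T]$. This proves Theorem \ref{Th-ap riori}.

If $\alpha>\frac12$, we may take $\sigma=\frac\alpha2>s_c$. Since $H^{\alpha/2}\subset L^4$, the conservation laws bound $\|u(t)\|_{H^{\alpha/2}}$ uniformly in time when $\kappa=1$. For small data they do so also when $\kappa=-1$, by a continuity argument. Iterating Theorem \ref{Th-apriori} with a fixed time step gives Theorem \ref{Th-global}.
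\end{proof}

\section{Modified mass densities}\label{sec-3}

In this section and the next we work near frequency one. Fix the integer $M$, and put $j_*=64(M+2)^2+1$. Fix a dyadic number $W_0\le100^{-j_*-2}$, and let $w_0=2^{-20}W_0$. Implicit constants may depend on $\alpha$ and $M$.

For a solution $u\in C([0,T];H^\infty)$, we measure the interactions between distant frequencies by
\begin{equation}\label{defE}
\cE_K=\sup\big\|P\cN_{>W_0K}\cdot(Pu)^z\big\|_{L^1([0,T]\times\R)} .
\end{equation}
The supremum is over $z\in\R$ and over $P=P_{\xi_0,8w_0K}$ with $\big||\xi_0|-K\big|\le K/100$. Throughout Sections \ref{sec-3} and \ref{sec-4} we assume that
\begin{equation}\label{H}
\sup_{t\in[0,T]}\|\Pi_1u(t)\|_2^2\le\mu,\qquad \cE_1\le\mu,\qquad T\le\mu^{-M},
\end{equation}
where $\mu>0$ is small in terms of $\alpha$ and $M$. We let $h$ be the largest dyadic number not exceeding $\mu^{M+2}$. Then $Th\le\mu^2$ and $n\sim\log(1/\mu)$.

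\subsection{Reduction to bilinear expressions}

Fix a real $\psi\in C_c^\infty((-1,1))$ whose integer translates add up to one. For dyadic $W\le W_0$, the \emph{pieces at scale $W$} are
\[
u_{\zeta,W}=\psi\Big(\frac{D-\zeta}{2^{-20}W}\Big)u,\qquad \zeta\in2^{-20}W\Z .
\]
A \emph{pair} is a triple $\pi=(\zeta,\zeta',W)$ with $\zeta,\zeta'\in2^{-20}W\Z$ and $|\zeta-\zeta'|\ge W/4$. We write $W_\pi=W$ and set
\[
b_\pi(t)=\int[u_{\zeta,W}]\,[u_{\zeta',W}]\,dx,\qquad
b(\xi,W)=\sum_{|\zeta-\xi|\le9W,\ |\zeta-\zeta'|\le4W}b_{(\zeta,\zeta',W)} .
\]
The next lemma is our form of the factorisation used in \cite{PPW}.

\begin{lemma}\label{lem-factor}
Let $u_1,\dots,u_4$ be pieces at scale $W$. Suppose that their frequency intervals contain points $\xi_1,\dots,\xi_4$ such that
\[
|\xi_i-\xi|\le8W,\qquad \chi_W(\xi_1,\xi_2,\xi_3)\ne0,\qquad |\xi_1-\xi_2+\xi_3-\xi_4|\le W/16 .
\]
Then $\int\prod_i[u_i]^{1/2}dx\le b(\xi,W)$.
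\end{lemma}

\begin{proof}
After exchanging the indices $1$ and $3$ if necessary, we have $W/2\le|\xi_1-\xi_2|\le2W$. The number $|\xi_3-\xi_4|$ differs from this one by at most $W/16$. So both $(u_1,u_2)$ and $(u_3,u_4)$ occur in $b(\xi,W)$, and we apply the Cauchy--Schwarz inequality.
\end{proof}

For the rest of this section, $|\xi_0-1|\le\frac1{100}$ and $w\in[h,w_0]$ is dyadic. We use the notation
\begin{equation}\label{notation}
v=P_{\xi_0,2^{14}w}u,\quad V=\omega'(\xi_0),\quad \Delta=w|\omega''(\xi_0)|,\quad
q(\xi_1,\xi_2)=\frac{\omega(\xi_1)-\omega(\xi_2)}{\xi_1-\xi_2}.
\end{equation}
We also put
\[
X_{\xi_0,w}(t)=\int|P\cN_{>W_0}|\;k_w*|Pu|\,dx,\qquad P=P_{\xi_0,8w_0},
\]
so that $\int_0^TX_{\xi_0,w}\,dt\les\cE_1$.

\begin{lemma}\label{lem-balance}
Let $r(\xi_1,\xi_2)$ be supported in $\{|\xi_i-\xi_0|\le8w\}$, let $a(\xi)=r(\xi,\xi)$, and suppose that $\|r\|_w+w\|a''\|\les1$. Put $w_1=2^{10}w$. Then, for $y\in\R\cup\{\infty\}$ and with $[v](\infty)=0$,
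\begin{align*}
|\partial_t\cM_r+\rho_{qr}|(y)\les{}&n^2\|v\|_2^2[v](y)+\sum_{h<W\le w_1}W\int b(\zeta,W)\,|a''|(d\zeta)\\
&+\sum_{w_1<W\le W_0}b(\xi_0,W)+X_{\xi_0,w}+h .
\end{align*}
\end{lemma}

\begin{proof}
The linear part of \eqref{eq} contributes $-\partial_x\rho_{qr}$ to $\partial_t\rho_r$. So $\partial_t\cM_r+\rho_{qr}$ is $\kappa$ times the primitive of $\rho_r(-i\cN,u)+\rho_r(u,-i\cN)$. We split
\[
\cN=\cN_{>W_0}+\sum_{w_1<W\le W_0}\cN_W+\cN_{\le w_1}.
\]

\step{Case 1: the first two terms.} We use the bound
\[
\|\rho_r(F,G)\|_1+\|\rho_r(G,F)\|_1\les\int|F|\,k_w*|G|\,dx .
\]
For $\cN_{>W_0}$ it gives $X_{\xi_0,w}$. For $\cN_W$, split the four copies of $u$ into pieces at scale $W$. By the support of $r$, only $O(1)$ quadruples contribute, and they satisfy the hypotheses of Lemma \ref{lem-factor} with $\xi=\xi_0$. By \eqref{phi}, each contributes $O\big(\int\prod_i[u_i]^{1/2}\big)=O(b(\xi_0,W))$.

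\step{Case 2: the last term.} Its contribution is $\cM_m(y)$, with the quartic symbol
\begin{align*}
m={}&-i\,r(\xi_1-\xi_2+\xi_3,\xi_4)\,\chi_{\le w_1}(\xi_1,\xi_2,\xi_3)\\
&+i\,r(\xi_1,\xi_2-\xi_3+\xi_4)\,\chi_{\le w_1}(\xi_2,\xi_3,\xi_4).
\end{align*}
The kernel of each term is the image, under a fixed linear map, of the tensor product of $\check r$ with two copies of the kernel of $\chi(\cdot/w_1)$. Hence $|m|_*\les1/w$. On $\Gamma$ we have $m=i\chi_{\le w_1}(a(\xi_1)-a(\xi_4))$.

We may replace $m$ by its symmetrisation $m_{\rm sym}$ under $(\xi_1,\xi_2)\leftrightarrow(\xi_3,\xi_4)$. Since $a(\xi)=\frac12\int|\xi-\zeta|\,a''(d\zeta)$, we get
\[
m_{\rm sym}=\frac i4\,\chi_{\le w_1}\int S_\zeta\,a''(d\zeta)\quad\text{on }\Gamma,\qquad
S_\zeta=\sum_{j=1}^4(-1)^{j+1}|\xi_j-\zeta| .
\]
On $\Gamma$, the function $S_\zeta$ vanishes unless $\zeta$ lies in the convex hull of the $\xi_j$. This is where the conservation of mass and momentum enters. It follows that, on $\Gamma$, the function $\chi_WS_\zeta$ coincides with
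\[
m_{W,\zeta}=\chi_W\,S_\zeta\;\chi\Big(\frac{\xi_1-\xi_2+\xi_3-\xi_4}{W/32}\Big)\prod_{j=1}^4\chi\Big(\frac{\xi_j-\zeta}{4W}\Big).
\]
For $W=h$ we use $\chi_{\le h}$ in place of $\chi_h$ here. By \eqref{onevar}, $\|m_{W,\zeta}\|_W\les W$, and so $|m_{W,\zeta}|_*\les1$. Therefore the symbol
\[
m'=m_{\rm sym}-\frac i4\sum_{h\le W\le w_1}\int m_{W,\zeta}\,a''(d\zeta)
\]
vanishes on $\Gamma$ and has $|m'|_*\les n/w$.

All these symbols are supported in $\{|\xi_j-\xi_0|\le2^{14}w\}$, so we may replace $u$ by $v$. Lemma \ref{lem-flux} and Bernstein's inequality $\|v\|_\infty^2\les w\|v\|_2^2$ give
\[
|\cM_{m'}(y)|\les n^2\|v\|_2^2[v](y)+nh\mu^2 .
\]
For $W>h$, splitting into pieces and using Lemma \ref{lem-factor}, we obtain $\|\rho_{m_{W,\zeta}}\|_1\les Wb(\zeta,W)$. The term $W=h$ contributes $O(hw^{-1}\|v\|_4^4)=O(h\mu^2)$. Since $n\mu^2\le1$, the proof is complete.
\end{proof}

\subsection{Removing the concentrated frequencies}

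We measure the concentration of the spectrum by
\[
d_t(\xi,W)=\sup_{R\ge W}\frac1R\int_{|\xi'-\xi|\le R}\big|\widehat{\Pi_1u}(t,\xi')\big|^2d\xi' .
\]
This function is continuous in $t$ and nonincreasing in $W$, and
\begin{equation}\label{compare}
d_t(\xi',W')\le\Big(1+\frac{W+|\xi-\xi'|}{W'}\Big)d_t(\xi,W).
\end{equation}
A pair $(\zeta,\zeta',W)$ is \emph{$\eta$-sparse at time $t$} if $d_t(\zeta,W)\le\eta$.

\begin{definition}\label{def-control}
Let $\xi_0\ne0$ and $0<w\le2^{-20}|\xi_0|$ be arbitrary, and use the notation \eqref{notation}. A \emph{bump} is a smooth function $r(\xi_1,\xi_2)$, supported in $\{|\xi_i-\xi_0|\le2w\}$, with $|\partial^\gamma r|\le w^{-|\gamma|}$ for $|\gamma|\le4$.

Let $m>0$, and let $\varphi\ge0$ satisfy $\|\varphi\|_1\le1$. We say that $(\xi_0,w)$ is \emph{$(m,\varphi)$-controlled} on a compact time interval $I$ if $\|v(t)\|_2^2\le m$ on $I$ and the following holds. For each bump $r$ there are a Lipschitz function $J$ on $I\times\R$ and a function $e(t)\ge0$ with $|J|\le m$ and $\int_Ie\,dt\le m$, such that almost everywhere
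\[
|\partial_yJ-\rho_r|\le\varphi*|v|^2,\qquad
|(\partial_t+V\partial_y)J+\rho_{(q-V)r}|\le\Delta\,\varphi*|v|^2+e(t).
\]
\end{definition}

This notion is invariant under $x\mapsto-x$ and under \eqref{scaling}, where $m$ scales like the mass and $\|\varphi\|_1$ does not change.

We return to $\xi_0$ near one. For $\lambda>0$ let
\begin{equation}\label{defe}
e^\lambda_{\xi_0,w}(t)=\sum_\pi\min(1,W_\pi/w)\,b_\pi(t)+X_{\xi_0,w}(t)+h .
\end{equation}
The sum is over the pairs $\pi=(\zeta,\zeta',W)$ that are $50\lambda$-sparse at time $t$ and satisfy
\[
W>h,\qquad |\zeta-\zeta'|\le4W,\qquad |\zeta-\xi_0|\le9(w+W).
\]
The point of the next result is that only sparse pairs appear in it.

\begin{proposition}\label{prop-modified}
Suppose that $d_t(\xi_0,w)\le d\le\lambda/16$ on a compact interval $I\subset[0,T]$.
\begin{itemize}
\item[(i)] For all $t,t'\in I$,
\[
\big|\|P_{\xi_0,w}u(t)\|_2^2-\|P_{\xi_0,w}u(t')\|_2^2\big|\les\frac{wd^2}\lambda+\int_Ie^\lambda_{\xi_0,w}\,dt .
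\]
\item[(ii)] For a suitable constant $C$, put
\[
m=C\Big(wd+\int_Ie^\lambda_{\xi_0,w}\,dt\Big),\qquad \varphi=C\Big(\frac d\lambda+n^2d\Big)\phi .
\]
If $\|\varphi\|_1\le1$, then $(\xi_0,w)$ is $(m,\varphi)$-controlled on $I$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $r$ be a bump and $a(\xi)=r(\xi,\xi)$. Let $p(\xi)=\chi(\frac{\xi-\xi_0}{4w})$ and $g=p(D)u$. Define
\[
f_{t,y}=|\widehat{g(t)}|^2+\big|\mathcal F\big(\mathbf 1_{(-\infty,y)}g(t)\big)\big|^2
\]
and, using Lemma \ref{lem-sweep} at level $\lambda$,
\[
J(t,y)=\cM_r(t,y)+\cM_r(t,\infty)+\int a''U_{f_{t,y}}\,d\zeta .
\]
We have $\|f_{t,y}\|_1\le16wd$ and $\|v\|_2^2\les wd$. Hence
\begin{equation}\label{Jsize}
|J-\cM_r(y)-\cM_r(\infty)|\les wd^2/\lambda,\qquad |J|\les wd .
\end{equation}
The map $(t,y)\mapsto f_{t,y}$ is continuously differentiable in $L^1_{\rm loc}$, with bounded derivatives. So $J$ is Lipschitz.

\step{Step 1: the derivatives of $J$.} Fix $(t,y)$ and write $f=f_{t,y}$. Since $|B_f|\le16wd/\lambda\le w$, the function $a_1=a_f-a$ is supported in $\{|\xi-\xi_0|\le3w\}$. By Lemma \ref{lem-sweep}(iii) and \eqref{onevar},
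\[
\|a_1\|_w\les w\|a_1''\|\les d/\lambda .
\]
Write $a_1=a_1^-+a_1^+$, where $a_1^\pm$ has kernel $\check a_1\mathbf 1_{\{\pm z>0\}}$, and put
\[
r_1(\xi_1,\xi_2)=p(\xi_1)p(\xi_2)\big(a_1^-(\xi_1)+a_1^+(\xi_2)\big).
\]
Then $\|r_1\|_w\les d/\lambda$ and $(r+r_1)(\xi,\xi)=a_f(\xi)$. By Plancherel's theorem,
\[
\int a_1\big|\mathcal F(\mathbf 1_{(-\infty,y')}g)\big|^2d\xi=\int\check a_1(z)\int_{\max(x,x+z)<y'}g(x+z)\overline{g(x)}\,dx\,dz=\cM_{r_1}(y').
\]
Thus $\int a_1f_{t',y'}=\cM_{r_1}(t',y')+\cM_{r_1}(t',\infty)$ for all $(t',y')$. By Lemma \ref{lem-sweep}(iv), at almost every $(t,y)$ the first derivatives of $J$ equal those of
\[
\cM_{r+r_1}(t,y)+\cM_{r+r_1}(t,\infty),
\]
computed with the symbol $r_1$ held fixed.

\step{Step 2: sparseness.} Let $\zeta$ lie in the support of $a_f''$, so that $\zeta\notin B_f$ and $|\zeta-\xi_0|\le3w$. We claim that $d_t(\zeta,W)\le4\lambda$ for all $W>0$. For radii $R\le w$ this follows from Lemma \ref{lem-sweep}(ii), because $f\ge|\widehat u|^2$ on $\{|\xi-\xi_0|\le4w\}$. For $R\ge w$ it follows from $d_t(\xi_0,w)\le\lambda/16$.

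By \eqref{compare}, every pair occurring in $b(\zeta,W)$ is $50\lambda$-sparse. So is every pair occurring in $b(\xi_0,W)$ with $W>w_1$.

\step{Step 3: conclusion.} Apply Lemma \ref{lem-balance} to $r+r_1$, at $y$ and at $\infty$. By Step 2 and $\|a_f''\|\les1/w$, all terms on its right-hand side except the first are $O(e^\lambda_{\xi_0,w})$. Also $\|(q-V)r_1\|_w\les wd/\lambda$. We obtain
\begin{align*}
|\partial_yJ-\rho_r|&=|\rho_{r_1}|\les\frac d\lambda[v],\\
|(\partial_t+V\partial_y)J+\rho_{(q-V)r}|&\les w\Big(\frac d\lambda+n^2d\Big)[v]+e^\lambda_{\xi_0,w}.
\end{align*}
Since $\Delta\sim w$, this proves (ii).

For (i), take for $r$ a fixed multiple of $\chi(\frac{\xi_1-\xi_0}w)\chi(\frac{\xi_2-\xi_0}w)$. Integrate $\partial_tJ$ from $t'$ to $t$ and let $y\to-\infty$. Then $\cM_r(y)$ and $\int_I[v](y)\,dt$ tend to zero, and we conclude by \eqref{Jsize}.
\end{proof}

\section{Bilinear estimates}\label{sec-4}

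We begin with the interaction estimate, which holds at any frequencies. Primes mark the objects attached to $(\xi_0',w')$.

\begin{lemma}\label{lem-bilinear}
Let $(\xi_0,w)$ be $(m,\varphi)$-controlled and $(\xi_0',w')$ be $(m',\varphi')$-controlled on $I$. Assume that $|V-V'|\ge10(\Delta+\Delta')$. Let $P=\vartheta(\frac{D-\xi_0}w)$ and $P'=\vartheta(\frac{D-\xi_0'}{w'})$, where $\vartheta$ is $\chi$ or $\psi$. Then, for all $z\in\R$,
\[
\|Pu\cdot(P'u)^z\|_{L^2(I\times\R)}^2\les\frac{mm'}{|V-V'|}+\iint_{I\times\R}\big(\Theta\,(H')^z+H\,(\Theta')^z\big),
\]
where $\Theta=\varphi*|v|^2$ and $H=(k_w+\varphi)*|v|^2$.
\end{lemma}

\begin{proof}
All primed functions are translated by $z$, and we omit this from the notation. Let $r,r'$ be bumps, with corresponding functions $J,J'$. Then
\[
|J_y|+|\rho_r|+\Delta^{-1}|\rho_{(q-V)r}|\les H,\qquad \|H(t)\|_1\les m,
\]
and likewise with primes. For Lipschitz functions we have
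\[
J_tJ_y'-J_yJ_t'=\partial_t(JJ_y')-\partial_y(JJ_t')
\]
in the sense of distributions. Integrate this against $\chi(y/R)$ and let $R\to\infty$. Since $|J_t'|$ is bounded by $e'(t)$ plus a function in $L^1(I\times\R)$, we get $\big|\iint(J_tJ_y'-J_yJ_t')\big|\les mm'$.

On the other hand, Definition \ref{def-control} gives
\[
J_tJ_y'-J_yJ_t'=\rho_r\rho_{qr'}-\rho_{qr}\rho_{r'}+O\big(|V-V'|(\Theta H'+H\Theta')+eH'+e'H\big).
\]
Consequently
\begin{equation}\label{divcurl}
\Big|\iint(\rho_r\rho_{qr'}-\rho_{qr}\rho_{r'})\Big|\les mm'+|V-V'|\iint(\Theta H'+H\Theta').
\end{equation}

Consider the box on which $\xi_1,\xi_2$ are within $4w$ of $\xi_0$, and $\xi_3,\xi_4$ are within $4w'$ of $\xi_0'$. There $|q(\xi_1,\xi_2)-V|\le5\Delta$ and $|q(\xi_3,\xi_4)-V'|\le5\Delta'$. So the function
\[
\frac{V'-V}{q(\xi_3,\xi_4)-q(\xi_1,\xi_2)}
\]
has bounded derivatives of every order once the box is rescaled to unit size. Cut it off smoothly, expand it in a Fourier series, and multiply by the symbols of $P,P,P',P'$. This gives bumps $r_j,r_j'$ and numbers $\gamma_j$, with $\sum|\gamma_j|\les1$, such that
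\[
(V'-V)|Pu|^2|P'u|^2=\sum_j\gamma_j\big(\rho_{r_j}\rho_{qr_j'}-\rho_{qr_j}\rho_{r_j'}\big).
\]
The lemma follows from \eqref{divcurl}.
\end{proof}

For $1\le j\le j_*$, let $\cP_j$ be the set of pairs $(\zeta,\zeta',W)$ with $|\zeta-\zeta'|\le100^jW$ and $|\zeta-1|\le100^jW_0$. We shall estimate
\[
Z_j(\eta)=\sum_{\pi\in\cP_j}W_\pi\int_{\{t\in[0,T]:\ \pi\text{ is }\eta\text{-sparse}\}}b_\pi(t)\,dt .
\]
The weight $W_\pi$ corresponds to the half derivative gained in the bilinear estimate for free waves.

The set $\cP_j$ contains $O(1/W)$ pairs at scale $W$. By Bernstein's inequality, each has $b_\pi\les n^2W\mu^2\les W$. So scale $W$ contributes $O(TW)$ to $Z_j(\eta)$, and in particular
\begin{equation}\label{trivial}
Z_j(\eta)\les T .
\end{equation}

\begin{proposition}\label{prop-recursion}
Let $\gamma=\frac1{32(M+2)}$ and $A=\mu^{-\gamma}$. There is a constant $C_*\ge1$ such that, for $j<j_*$ and $\mu^{7/8}\le\eta\le\mu^{3/4}$,
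\[
Z_j(\eta)\le\mu^{4/3}+\mu^{\gamma/2}Z_{j+1}(C_*\eta)+\mu^{1/2}Z_{j+1}(50A\eta).
\]
\end{proposition}

\begin{proof}
The scales $W<2^{20}h$ contribute $O(Th)=O(\mu^2)$. So let $\pi=(\zeta,\zeta',W)\in\cP_j$ with $w=2^{-20}W\ge h$. Put $\lambda=A\eta$ and
\[
e_\pi=\sum_{w\le R\le w_0,\ R\ {\rm dyadic}}\big(e^\lambda_{\zeta,R}+e^\lambda_{\zeta',R}\big).
\]
Call an interval $I=[t_0,t_1]\subset[0,T]$ \emph{short} if $\pi$ is $\eta$-sparse at time $t_0$ and $\int_Ie_\pi\,dt\le\eta w$.

\step{Step 1: sparseness persists on a short interval.} Let $\xi_0\in\{\zeta,\zeta'\}$. By \eqref{compare}, $d_{t_0}(\xi_0,w)\le C_1\eta$. We claim that
\begin{equation}\label{persist}
d_t(\xi_0,w)\le C_2\eta\qquad\text{for }t\in I,
\end{equation}
where $C_2\ge C_1$ is a large constant. By continuity we may assume \eqref{persist} with $2C_2$ in place of $C_2$.

For dyadic $R\in[w,w_0]$, Proposition \ref{prop-modified}(i) gives
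\[
\int_{|\xi-\xi_0|\le R}|\widehat u(t)|^2d\xi\le2C_1\eta R+C\Big(\frac{C_2^2}A\eta R+\eta w\Big).
\]
If $\mu$ is so small that $A\ge C_2^2$, the right-hand side is $O(\eta R)$, with a constant independent of $C_2$. For $R\ge w_0$ we simply use $\|\Pi_1u\|_2^2\le\mu\le\eta R$. This proves \eqref{persist}.

\step{Step 2: the estimate on a short interval.} By \eqref{persist} and Proposition \ref{prop-modified}(ii), both $(\zeta,w)$ and $(\zeta',w)$ are controlled on $I$, with
\[
m\les\eta W,\qquad \varphi=C\theta\phi,\qquad \theta=A^{-1}+n^2\eta .
\]
Here $|V-V'|\sim W$ and $|V-V'|\ge10(\Delta+\Delta')$. Since
\[
b_\pi=\int(\phi*\phi)(z)\,\|u_{\zeta,W}\,u_{\zeta',W}^z\|_2^2\,dz,
\]
Lemma \ref{lem-bilinear} and \eqref{phi} give
\[
\int_Ib_\pi\,dt\les n^2\eta^2W+n^2\theta\int_I\int[v][v']\,dx\,dt .
\]
Split $v$ and $v'$ into pieces at scale $W/2$. Their centres lie within $W/30$ of $\zeta$ and $\zeta'$ respectively. They form $O(1)$ pairs $\pi'\in\cP_{j+1}$, for which we write $\pi'\prec\pi$. By \eqref{persist} and \eqref{compare}, these pairs are $C_*\eta$-sparse throughout $I$, with $C_*=2C_2$. By \eqref{phi},
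\[
\int[v][v']\,dx\les n^2\sum_{\pi'\prec\pi}b_{\pi'} .
\]

\step{Step 3: summation in time.} The set of times at which $\pi$ is $\eta$-sparse is closed. Cover it from left to right by short intervals with disjoint interiors, taking each one as long as possible. All but the last have $\int_Ie_\pi=\eta w$, so their number is at most $1+(\eta w)^{-1}\int_0^Te_\pi$. Hence the contribution of $\pi$ to $Z_j(\eta)$ is bounded by a constant times
\begin{equation}\label{onepair}
n^2\eta^2W^2+n^2\eta W\int_0^Te_\pi\,dt+n^4\theta\sum_{\pi'\prec\pi}W_{\pi'}\int_{\{\pi'\text{ is }C_*\eta\text{-sparse}\}}b_{\pi'}\,dt .
\end{equation}

\step{Step 4: summation over pairs.} The first terms in \eqref{onepair} add up to $O(n^2\eta^2)$. The third terms add up to $O(n^4\theta Z_{j+1}(C_*\eta))$.

For the second terms, note that every pair $\pi'$ occurring in $e_\pi$ belongs to $\cP_{j+1}$. Fix such a pair $\pi'$ and the dyadic numbers $W\les R$. If $\pi'$ occurs in $e^\lambda_{\zeta,R}+e^\lambda_{\zeta',R}$, then $\zeta$ lies in a fixed interval of length $O(R+W_{\pi'})$. This happens for $O((R+W_{\pi'})/W)$ pairs $\pi$ at scale $W$. The total coefficient of $b_{\pi'}$ is therefore
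\[
\les(R+W_{\pi'})\min(1,W_{\pi'}/R)\les W_{\pi'} .
\]
There are $O(n^2)$ choices of $(W,R)$. Thus
\[
\sum_\pi W_\pi\int_0^Te_\pi\,dt\les n^2\big(Z_{j+1}(50\lambda)+\cE_1+Th\big).
\]
Since $\cE_1+Th\les\mu\le\eta$, we arrive at
\[
Z_j(\eta)\les n^4\big(\eta^2+\theta Z_{j+1}(C_*\eta)+\eta Z_{j+1}(50A\eta)\big).
\]
This implies the proposition for small $\mu$, because $\eta\le\mu^{3/4}$ and $n\sim\log(1/\mu)$.
\end{proof}

\begin{proposition}\label{prop-unit}
Fix a dyadic $w_*\le w_0$, and assume \eqref{H} with $\mu$ small in terms of $\alpha$, $M$ and $w_*$. Then $(1,w_*)$ is $(m,\varphi)$-controlled on $[0,T]$, with $m\les\mu$ and $\|\varphi\|_1\le\mu^{1/10}$. Moreover,
\[
\sup_{t\in[0,T]}\big|\|P_{1,w_*}u(t)\|_2^2-\|P_{1,w_*}u_0\|_2^2\big|\les\mu^{9/8}+\cE_1 .
\]
\end{proposition}

\begin{proof}
Starting from $Z_1(\mu^{7/8})$, apply Proposition \ref{prop-recursion} repeatedly. Stop expanding a term as soon as its coefficient is at most $\mu^{M+2}$. This takes at most $2(M+2)/\gamma=j_*-1$ steps.

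A term that is still being expanded has collected fewer than $2(M+2)$ factors $\mu^{1/2}$. Its level is therefore at most
\[
(50C_*)^{j_*}A^{2(M+2)}\mu^{7/8}=(50C_*)^{j_*}\mu^{13/16}\le\mu^{3/4},
\]
so the proposition applies to it. By \eqref{trivial}, each of the at most $2^{j_*}$ final terms is $O(\mu^{M+2}T)=O(\mu^2)$. We conclude that
\[
Z_1(\mu^{7/8})\les\mu^{4/3}.
\]

Now apply Proposition \ref{prop-modified} on $[0,T]$, with $\xi_0=1$, $w=w_*$, $d=\mu/w_*$ and $\lambda=\mu^{7/8}/50$. The pairs in \eqref{defe} belong to $\cP_1$, so $\int_0^Te^\lambda_{1,w_*}\les\mu^{4/3}+\cE_1$. Since $d/\lambda\les\mu^{1/8}$, both assertions follow.
\end{proof}

\section{Trilinear estimate and proof of the main proposition}\label{sec-5}

We now prove Proposition \ref{prop-main}. Fix a dyadic $w_*\le2^{-30}W_0/M$, and put
\[
P_\xi=P_{\xi,w_*|\xi|},\qquad C_0=8L^2/w_*,\qquad \delta=W_0/100 .
\]
Implicit constants may now depend on $L$ as well, but not on $\eps$. Note that $g_K\les\eps$ for all $K>0$.

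Let $\cE_K$ be defined by \eqref{defE} on $[0,T']$. Since $u\in C([0,T'];H^\infty)$ and $c_K$ decays at most polynomially, the quantities
\[
\sup_Kc_K^{-2}\sup_{t\le T'}\|\Pi_Ku(t)\|_2^2\qquad\text{and}\qquad\sup_Kc_K^{-2}\cE_K
\]
are finite and continuous in $T'$. We may therefore make the bootstrap assumption
\begin{equation}\label{boot}
\sup_{t\le T'}\|\Pi_Ku(t)\|_2^2\le2C_0c_K^2,\qquad \cE_K\le c_K^2\qquad\text{for all }K>0 .
\end{equation}
It suffices to improve both bounds by a factor of two.

\subsection{Control at each frequency}

Let $|\xi|=K$, and suppose first that $TK^\alpha\ge1$. Apply the scaling \eqref{scaling}, and the reflection $x\mapsto-x$ if $\xi<0$. The new solution satisfies \eqref{H} with $\mu=2C_0g_K^2$. Indeed, $\mu\le g_K$ for small $\eps$, so \eqref{envelope} gives $TK^\alpha\le\mu^{-M}$.

By Proposition \ref{prop-unit}, $(\xi,w_*K)$ is $(m,\varphi)$-controlled on $[0,T']$, with
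\begin{equation}\label{controlK}
m\les c_K^2,\qquad \|\varphi\|_1\le(TK^\alpha)^{-1/(10M)} .
\end{equation}
The same proposition gives
\begin{equation}\label{massK}
\big|\|P_\xi u(t)\|_2^2-\|P_\xi u_0\|_2^2\big|\les\eps^{1/4}c_K^2+\cE_K .
\end{equation}

The bound \eqref{massK} also holds when $TK^\alpha<1$. In that case we integrate
\[
\frac d{dt}\|P_\xi u\|_2^2=2\kappa\operatorname{Im}\int P_\xi\cN\,\overline{P_\xi u}\,dx .
\]
The part $\cN_{>W_0K}$ contributes $O(\cE_K)$. The part $\cN_{\le W_0K}$ involves only $\Pi_Ku$. By Bernstein's inequality it contributes $O(TKc_K^4)=O(g_K^2c_K^2)$.

\subsection{Separated frequencies}

We say that $\xi,\xi'\ne0$ are \emph{$\delta$-separated} if $|\xi-\xi'|\ge\delta\max(|\xi|,|\xi'|)$.

\begin{lemma}\label{lem-separated}
If $\xi,\xi'$ are $\delta$-separated, then
\begin{equation}\label{separated}
\sup_z\|P_\xi u\cdot(P_{\xi'}u)^z\|_{L^2([0,T']\times\R)}\les g_Kc_{K'},
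\end{equation}
where $K=\min(|\xi|,|\xi'|)$ and $K'=\max(|\xi|,|\xi'|)$.
\end{lemma}

\begin{proof}
For any $\xi,\xi'\ne0$, let $\beta(\xi,\xi')$ be the square of the left-hand side of \eqref{separated} divided by $g_K^2c_{K'}^2$. Bernstein's inequality gives
\begin{equation}\label{betatrivial}
\beta(\xi,\xi')\les TK\ell_K^{-2}=\max(1,TK^\alpha).
\end{equation}
So we may assume that $TK^\alpha\ge2$.

Suppose for the moment only that $\xi,\xi'$ are $\frac\delta2$-separated and $TK^\alpha\ge1$. Then
\[
|\omega'(\xi)-\omega'(\xi')|\ge\tfrac\delta2\alpha(1-\alpha)K^{\alpha-1},\qquad
\Delta+\Delta'\le2w_*\alpha(1-\alpha)K^{\alpha-1},
\]
and Lemma \ref{lem-bilinear} applies. The function $v$ in that lemma is a sum of $O(1)$ terms $QP_{\xi_1}u$, where $|\xi_1-\xi|\le2^{15}w_*|\xi|$ and $Q$ is a multiplier whose kernel has $L^1$ norm $O(1)$. The same holds for $v'$. By \eqref{controlK},
\[
\beta(\xi,\xi')\les1+(TK^\alpha)^{-1/(10M)}\sup\beta(\xi_1,\xi_1'),
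\]
where the supremum is over such $\xi_1,\xi_1'$.

Start from a $\delta$-separated couple and apply this inequality $10M$ times. By the choice of $w_*$, all the couples that occur are $\frac\delta2$-separated, and $K$ changes by less than a factor of two. We finish with \eqref{betatrivial}.
\end{proof}

\subsection{The trilinear estimate}

\begin{lemma}\label{lem-trilinear}
For all $K>0$ we have $\cE_K\les\eps^2c_K^2$.
\end{lemma}

\begin{proof}
Let $\Lambda=\pm(1+w_*/2)^\Z$. Using dilates of one smooth function, write $u=\sum_{\zeta\in\Lambda}u_\zeta$, where $u_\zeta$ has frequencies in $\{|\xi-\zeta|\le w_*|\zeta|\}$. Lemma \ref{lem-separated} also holds for these functions. Insert this decomposition in \eqref{defE}. Each term is bounded by a constant times
\begin{equation}\label{quadruple}
\sup_{z_1,\dots,z_4}\big\|u_{\zeta_1}^{z_1}u_{\zeta_2}^{z_2}u_{\zeta_3}^{z_3}u_{\zeta_4}^{z_4}\big\|_{L^1([0,T']\times\R)} .
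\end{equation}
The term vanishes unless the frequency intervals contain points $\xi_1,\dots,\xi_4$ with $\big||\xi_4|-K\big|\le K/50$ and
\begin{equation}\label{support}
|\xi_1-\xi_2+\xi_3-\xi_4|\le2^{-15}W_0K,\qquad \max(|\xi_1-\xi_2|,|\xi_3-\xi_2|)\ge W_0K .
\end{equation}

We claim that the $\zeta_i$ can be divided into two $\delta$-separated couples. Suppose not. Then each of the three possible divisions contains a couple that is not separated, and any two of these couples share an index. So three of the $\xi_i$ lie within $3\delta R$ of one another, where $R$ is their largest modulus. By the first condition in \eqref{support}, all four lie within $6\delta R+2^{-15}W_0K$ of one another. This forces $R\le2K$, and then contradicts the second condition.

Let $K_1\ge K_2\ge K_3\ge K_4$ be the moduli of the $\zeta_i$. By \eqref{support}, $K_1\sim K_2$, and one of the $K_i$ is comparable to $K$. If $K_3\le K_2/2$, we couple $K_1$ with $K_3$ and $K_2$ with $K_4$. Otherwise we use the division given by the claim. In both cases the Cauchy--Schwarz inequality and Lemma \ref{lem-separated} bound \eqref{quadruple} by $O(c_{K_1}^2g_{K_3}g_{K_4})$.

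\step{Case 1: $K_1\sim K$.} By \eqref{envelope}, these terms add up to $O(\eps^2c_K^2)$.

\step{Case 2: $K_1\gg K$.} Now $K_3$ or $K_4$ is comparable to $K$. Since $\ell$ is increasing and $c$ is nonincreasing, we have $\ell_Kc_{K_1}^2\le c_Kg_{K_1}$. So these terms add up to at most a constant times
\[
\eps\,\ell_Kc_K\sum_{K_1\ge K}c_{K_1}^2\le\eps c_K^2\sum_{K_1}g_{K_1}\les\eps^2c_K^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-main}]
For small $\eps$, Lemma \ref{lem-trilinear} gives $\cE_K\le\frac12c_K^2$. Together with \eqref{massK}, it also gives
\[
\|P_\xi u(t)\|_2^2\le2c_{|\xi|}^2\qquad\text{for all }\xi\ne0 .
\]
The set $\{K/2\le|\xi'|\le2K\}$ is covered by at most $4/w_*$ intervals $\{|\xi'-\xi|\le w_*|\xi|\}$ with $|\xi|\ge K/2$. Hence
\[
\|\Pi_Ku(t)\|_2^2\le8w_*^{-1}c_{K/2}^2\le C_0c_K^2 .
\]
Both bounds in \eqref{boot} are improved by a factor of two, and the proof is complete.
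\end{proof}

\begin{thebibliography}{99}

\bibitem{CHKL} Y. Cho, G. Hwang, S. Kwon, S. Lee, \emph{Well-posedness and ill-posedness for the cubic fractional Schr\"odinger equations}, Discrete Contin. Dyn. Syst. 35 (2015).

\bibitem{CP} A. Choffrut, O. Pocovnicu, \emph{Ill-posedness of the cubic nonlinear half-wave equation and other fractional NLS on the real line}, Int. Math. Res. Not. (2018).

\bibitem{CCT} M. Christ, J. Colliander, T. Tao, \emph{A priori bounds and weak solutions for the nonlinear Schr\"odinger equation in Sobolev spaces of negative order}, J. Funct. Anal. 254 (2008).

\bibitem{CGT} J. Colliander, M. Grillakis, N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{Dinh} V. D. Dinh, \emph{Well-posedness of nonlinear fractional Schr\"odinger and wave equations in Sobolev spaces}, Int. J. Appl. Math. 31 (2018).

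\bibitem{Graf} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).

\bibitem{GS} B. Gustafsson, M. Sakai, \emph{Properties of some balayage operators, with applications to quadrature domains and moving boundary problems}, Nonlinear Anal. 22 (1994).

\bibitem{HS} Y. Hong, Y. Sire, \emph{On fractional Schr\"odinger equations in Sobolev spaces}, Commun. Pure Appl. Anal. 14 (2015).

\bibitem{IMT} M. Ifrim, R. Martinez, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS}, arXiv:2608.17156.

\bibitem{IT1} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi 11 (2023).

\bibitem{IT2} M. Ifrim, D. Tataru, \emph{Long time solutions for 1D cubic dispersive equations, Part II: the focusing case}, Vietnam J. Math. 52 (2024).

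\bibitem{IT3} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schr\"odinger flow}, arXiv:2306.00570.

\bibitem{IT4} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, preprint (2024).

\bibitem{IP} A. D. Ionescu, F. Pusateri, \emph{Nonlinear fractional Schr\"odinger equations in one dimension}, J. Funct. Anal. 266 (2014).

\bibitem{KSM} C. Klein, C. Sparber, P. Markowich, \emph{Numerical study of fractional nonlinear Schr\"odinger equations}, Proc. R. Soc. A 470 (2014).

\bibitem{KT} H. Koch, D. Tataru, \emph{A priori bounds for the 1D cubic NLS in negative Sobolev spaces}, Int. Math. Res. Not. (2007).

\bibitem{LP} L. Levine, Y. Peres, \emph{Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile}, Potential Anal. 30 (2009).

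\bibitem{MMT} A. J. Majda, D. W. McLaughlin, E. G. Tabak, \emph{A one-dimensional model for dispersive wave turbulence}, J. Nonlinear Sci. 7 (1997).

\bibitem{PPW} M. Panthee, J. Patterson, Y. Wang, \emph{On the well-posedness of the initial value problem for the MMT model}, arXiv:2601.07771.

\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Tao1} T. Tao, \emph{Multilinear weighted convolution of $L^2$ functions, and applications to nonlinear dispersive equations}, Amer. J. Math. 123 (2001).

\bibitem{Tao2} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).

\bibitem{Th} J. Thirouin, \emph{On the growth of Sobolev norms of solutions of the fractional defocusing NLS equation on the circle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

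\bibitem{ZDP} V. Zakharov, F. Dias, A. Pushkarev, \emph{One-dimensional wave turbulence}, Phys. Rep. 398 (2004).

\end{thebibliography}

\end{document}
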